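\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{corollaryA}{Corollary A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tors}{\operatorname{tors}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\detp}{{\det}^{+}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\odd}{\mathrm{odd}}

\title[Amenable subgroups and $L^2$-torsion]%
{Admissible families of amenable subgroups\\ with applications to $L^2$-torsion\\ and the growth of torsion in homology}
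\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finite aspherical complex has vanishing $L^2$-torsion whenever its fundamental group is sofic and has an infinite amenable normal subgroup. For sofic groups this settles a conjecture of L\"uck, which was known when the subgroup is elementary amenable or is the whole group. The normal subgroup may be replaced by any admissible family of infinite amenable subgroups. The proof rests on the collapse of Kropholler's spectral sequence for such a family, with coefficients designed to retain information about determinants. The same collapse shows that torsion in homology grows subexponentially.
\end{abstract}

\maketitle

Let $X$ be a finite aspherical complex with fundamental group $G$, and suppose to begin with that $G$ has a central element $z$ of infinite order. Multiplication by $1-z$ is a null-homotopic endomorphism of the chain complex of the universal cover $\widetilde X$. Because $1-z$ is injective on $\ell^2G$, the $L^2$-Betti numbers of $\widetilde X$ vanish. Because its Fuglede--Kadison determinant is $1$, the $L^2$-torsion $\rho^{(2)}(\widetilde X)$ vanishes too, provided that matrices over $\Z G$ are known to have determinant at least $1$. Both arguments can be read as the collapse of a Lyndon--Hochschild--Serre spectral sequence, since $\langle z\rangle$ has no cohomology with coefficients on which $1-z$ is invertible.

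Cheeger and Gromov \cite{cg} proved that the first conclusion needs only an infinite amenable normal subgroup. The corresponding assertion about torsion is the last part of Conjecture 11.3 in L\"uck's book \cite{luck}: for a closed aspherical manifold $X$,
\begin{center}
infinite amenable normal subgroup in $\pi_1X$ $\implies$ $\rho^{(2)}(\widetilde X)=0$.
\end{center}
Two general cases are known. Wegner \cite{wegner} dealt with \emph{elementary} amenable normal subgroups, assuming the determinant conjecture for $G$. Li and Thom \cite{lithom} used entropy to deal with the case in which $G$ itself is amenable. One cannot simply insert their theorem into the fibration formula for $L^2$-torsion, because neither the normal subgroup nor the quotient need have a finite classifying space. Nor can one copy the method of Cheeger and Gromov, which ignores errors of small dimension. After cutting along a Rokhlin tower, both $1-z$ and $2-z$ become integrally invertible up to such an error, yet their determinants are $1$ and $2$.

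Our main result, Theorem B, proves the conjecture whenever $G$ is sofic, and so in particular whenever $G$ is residually finite. It applies to all finite aspherical complexes. Soficity is used only to supply a lower bound for determinants; we do not remove this hypothesis, and we comment on it in \S6. On the other hand we need much less than normality. The appropriate notion is due to Kropholler \cite{krop}.

\begin{definition}\label{def:adm}
A non-empty family $\mathcal S$ of subgroups of a group is \emph{admissible} if it is invariant under conjugation and every finite intersection of its members contains one of its members.
\end{definition}

We shall be concerned with admissible families of infinite amenable subgroups. They arise in the following ways.
\begin{itemize}
\item An infinite amenable normal subgroup forms such a family by itself. More generally, if an infinite amenable subgroup is commensurable with all its conjugates, then its commensurability class is such a family.
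\item If $A$ is amenable and any finitely many conjugates of $A$ have infinite intersection, then these intersections form such a family. Bader, Furman and Sauer \cite{bfs} studied $L^2$-Betti numbers under conditions of this kind.
\end{itemize}

Kropholler showed that an admissible family can take the place of the normal subgroup in the Lyndon--Hochschild--Serre spectral sequence, and that vanishing of cohomology therefore passes from the members of the family to the whole group. Our plan is to find coefficients to which this applies. They must be coarse enough that every infinite amenable group is acyclic, and fine enough to distinguish $1-z$ from $2-z$.

The coefficients are constructed in \S1 and the spectral sequence is shown to collapse in \S2. The outcome is a matrix identity in which only one factor of the error term is under control. In \S3 we prove that this is enough to estimate determinants, and Theorem B follows in \S4. The short \S5 applies the same identity to the homology of subgroups of finite index. We finish with some remarks on graphs of groups and on the hypotheses.

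Several ingredients come from earlier work. The use of an integral crossed product to study $L^2$-torsion is due to L\"uck, Sauer and Wegner \cite{lsw}. Coefficients in which errors of small dimension disappear are used by Sauer and Thom \cite{st}. Weighing a small dimension against the logarithm of a norm is the principle behind the cheap rebuildings of Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{abfg}, and behind the dynamical bounds of Li, L\"oh, Moraschini, Sauer and Uschold \cite{llmsu2}, who also use Rokhlin towers for amenable groups.

\section{The coefficient modules}

Throughout, $G$ is a countably infinite group. Let $\Omega=\{0,1\}^G$, with the product $\mu$ of the uniform measures and the shift action $(g\omega)(h)=\omega(g^{-1}h)$. This action preserves $\mu$ and is essentially free. Put
$$R=C(\Omega,\Z)\rtimes G.$$
The elements of $R$ are the finite sums $\sum f_gg$ in which each $f_g:\Omega\to\Z$ is locally constant, and $(gfg^{-1})(\omega)=f(g^{-1}\omega)$. Thus $R$ contains $\Z G$, and it is a $*$-subring of the finite von Neumann algebra $\N=L^\infty(\Omega)\rtimes G$. The trace $\tr(\sum f_gg)=\int f_1\,d\mu$ extends the usual trace on the group von Neumann algebra. We extend $\tr$ to square matrices by summing along the diagonal. The operator norm is denoted by $\|\cdot\|$.

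\begin{definition}
The \emph{weight} of a rectangular matrix $y$ over $\N$ is
$$c(y)=\tr\log(1+y^*y)=\tr\log(1+yy^*).$$
\end{definition}

\begin{lemma}\label{lem:weight}
For matrices of compatible sizes,
\begin{enumerate}
\item $c(ry)\le\max\{1,\|r\|^2\}\,c(y)$;
\item the block diagonal matrix $y\oplus y'$ has weight $c(y)+c(y')$;
\item the block row $(y\ \ y')$ has weight at most $c(y)+c(y')$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), use $y^*r^*ry\le\|r\|^2y^*y$, the operator monotonicity of the logarithm, and the inequality $\log(1+\kappa t)\le\kappa\log(1+t)$ for $\kappa\ge1$. Part (2) is clear. For (3), put $a=(1+yy^*)^{1/2}$. Then
$$1+yy^*+y'y'^*=a\bigl(1+(a^{-1}y')(a^{-1}y')^*\bigr)a.$$
By multiplicativity of the Fuglede--Kadison determinant the block row has weight $c(y)+c(a^{-1}y')$. Since $\|a^{-1}\|\le1$, we can apply (1).
\end{proof}

\begin{definition}
Let $V$ be a left $R$-module. For $v\in V$ put
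$$|v|=\inf\{c(y)\ :\ y=(y_1\ \cdots\ y_l)\text{ is a row over }R\text{ and }v\in y_1V+\dots+y_lV\}.$$
Let $\widehat V$ be the group of all sequences $(v_i)$ in $V$, modulo those for which $|v_i|\to0$.
\end{definition}

Lemma \ref{lem:weight} gives
\begin{equation}\label{eq:size}
|v+v'|\le|v|+|v'|,\qquad |rv|\le\max\{1,\|r\|^2\}\,|v|\quad(r\in R).
\end{equation}
Hence $\widehat V$ is a well-defined left $R$-module, and in particular a $\Z G$-module. The useful feature of the definition is that
\begin{equation}\label{eq:uniform}
|yv|\le c(y)\qquad(y\in R,\ v\in V),
\end{equation}
a bound which does not depend on $v$.

\section{Collapse of the spectral sequence}

The next lemma is the only place where amenability is used. For a locally constant function $\phi:\Omega\to G$, write $p_h\in R$ for the characteristic function of $\phi^{-1}(h)$ and put
$$u_\phi=\sum_hp_hh\in R.$$
The sum is finite because $\Omega$ is compact.

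\begin{lemma}\label{lem:tower}
Let $H\le G$ be infinite and amenable. There are locally constant functions $\phi_m:\Omega\to H$ such that, as $m\to\infty$,
\begin{enumerate}
\item $\mu\{\omega:\phi_m(k\omega)\ne k\phi_m(\omega)\}\to0$ for each $k\in H$;
\item $c(u_{\phi_m})\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Discard a null set, so that the action is free. By the theorem of Ornstein and Weiss \cite{ow}, the orbit relation of $H$ is almost everywhere an increasing union of Borel equivalence relations $\mathcal F_m$ with finite classes. Let $T_m$ be a Borel transversal for $\mathcal F_m$. Its measure is the integral of the reciprocal of the size of the $\mathcal F_m$-class. The $H$-orbits are infinite, so $\mu(T_m)\to0$.

Let $\psi_m(\omega)$ be the element $h\in H$ for which $h^{-1}\omega$ is the point of $T_m$ in the class of $\omega$. Then $\psi_m(k\omega)=k\psi_m(\omega)$ whenever $k\omega$ and $\omega$ are $\mathcal F_m$-equivalent. Choose a locally constant $\phi_m:\Omega\to H$ which agrees with $\psi_m$ outside a set of measure at most $1/m$. Then (1) holds.

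Write $\phi=\phi_m$ and $T=T_m$. The $p_h$ are orthogonal projections, so $u_\phi^*u_\phi=\sum h^{-1}p_hh$ is the function
$$\theta(\omega)=\#\{h:\phi(h\omega)=h\}.$$
Invariance of $\mu$ gives $\int\theta\,d\mu=1$ and
$$\int_{\Omega\smallsetminus T}\theta\,d\mu=\mu\{\omega:\phi(\omega)^{-1}\omega\notin T\}\le1/m.$$
Using Jensen's inequality on $T$, and $\log(1+\theta)\le\theta$ elsewhere, we find that
$$c(u_\phi)=\int\log(1+\theta)\,d\mu\le\mu(T)\log\Bigl(1+\frac1{\mu(T)}\Bigr)+\frac1m.$$
This proves (2).
\end{proof}

\begin{proposition}\label{prop:amenable}
If $H\le G$ is infinite and amenable, then $H^q(H,\widehat V)=0$ for every left $R$-module $V$ and every $q\ge0$.
\end{proposition}
\begin{proof}
We use homogeneous cochains. Thus $C^q(H,V)$ consists of the equivariant functions $H^{q+1}\to V$, and the coboundary $\delta$ is the usual alternating sum.

\medskip\noindent{\it Step 1. An approximate contraction of $C^*(H,V)$.}
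Fix $m$ and write $\phi=\phi_m$. For $g,h\in H$ put $p^g_h=gp_{g^{-1}h}g^{-1}$. This is the characteristic function of the set of $\omega$ with $g\phi(g^{-1}\omega)=h$. For fixed $g$, only finitely many $p_h^g$ are non-zero and their sum is $1$. Also $kp^g_h=p^{kg}_{kh}k$ for $k\in H$. Hence the formula
$$(S_mf)(h_0,\dots,h_{q-1})=\sum_{h\in H}p^{h_0}_h\,f(h,h_0,\dots,h_{q-1})$$
defines a map $S_m:C^q(H,V)\to C^{q-1}(H,V)$ for $q\ge1$. Let $S_m$ be zero on $C^0(H,V)$, and put $E_m=1-\delta S_m-S_m\delta$.

When $q\ge1$, the terms cancel as they do for a cone, except at the face opposite $h_0$. What remains is
$$(E_mf)(h_0,\dots,h_q)=\sum_h\bigl(p^{h_0}_h-p_h^{h_1}\bigr)f(h,h_1,\dots,h_q).$$
This element lies in $1_BV$, where $B$ is the clopen set on which $h_0\phi(h_0^{-1}\omega)\ne h_1\phi(h_1^{-1}\omega)$. We have $c(1_B)=\mu(B)\log2$. This tends to $0$ as $m\to\infty$, by Lemma \ref{lem:tower}(1) with $k=h_0^{-1}h_1$.

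When $q=0$ we have
$$(E_mf)(h_0)=\sum_hp_h^{h_0}f(h)=h_0u_\phi f(1),$$
and $c(h_0u_\phi)=c(u_\phi)$ tends to $0$ by Lemma \ref{lem:tower}(2).

In either case \eqref{eq:uniform} shows that, for each $s\in H^{q+1}$,
\begin{equation}\label{eq:error}
\sup_{f\in C^q(H,V)}|(E_mf)(s)|\longrightarrow0\quad\text{as }m\to\infty.
\end{equation}

\medskip\noindent{\it Step 2. A diagonal argument.}
Let $f$ be a $q$-cocycle with values in $\widehat V$. Since $H$ acts freely on $H^{q+1}$, we can represent $f$ by a sequence of cochains $f_i\in C^q(H,V)$. The cocycle condition says that $|\delta f_i(s)|\to0$ for each $s\in H^{q+2}$. By \eqref{eq:size}, it follows that $|(S_m\delta f_i)(s)|\to0$ as $i\to\infty$, for each fixed $m$ and $s\in H^{q+1}$.

There are only countably many $s$. We can therefore choose $m(i)\to\infty$ so slowly that $|(S_{m(i)}\delta f_i)(s)|\to0$ for every $s$. Now
$$f_i-\delta S_{m(i)}f_i=S_{m(i)}\delta f_i+E_{m(i)}f_i,$$
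and by \eqref{eq:error} the right hand side represents the zero cochain with values in $\widehat V$. So $f$ is the coboundary of the cochain represented by $(S_{m(i)}f_i)$. When $q=0$ this means that $f=0$.
\end{proof}

We now need the following result, which is Theorem A of \cite{krop} together with the description of $H^q(\mathcal S,-)$ given in \S1 of that paper. It is stated there for right modules, which makes no difference.

\begin{theorem}[Kropholler]\label{thm:krop}
Let $\mathcal S$ be an admissible family in a group $L$ and let $M$ be a $\Z L$-module. There is a first quadrant spectral sequence
$$H^p\bigl(L/\mathcal S,H^q(\mathcal S,M)\bigr)\implies H^{p+q}(L,M),\qquad H^q(\mathcal S,M)=\varinjlim_{H\in\mathcal S}H^q(H,M).$$
Here $H^p(L/\mathcal S,-)$ denotes the $p$th derived functor of the $L$-fixed points, taken in the category of $\Z L$-modules in which each element is fixed by some member of $\mathcal S$.
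\end{theorem}

With $M=\widehat V$ and a family of infinite amenable subgroups, Proposition \ref{prop:amenable} makes the whole $E_2$-page zero. We have proved:

\begin{theoremA}
Let $L$ be a subgroup of $G$ which has an admissible family of infinite amenable subgroups. Then $H^*(L,\widehat V)=0$ for every left $R$-module $V$.
\end{theoremA}

To make use of this, let $F_*$ be a resolution of $\Z$ by free left $\Z G$-modules, and suppose that $F_q$ has finite rank $n_q$ for $q\le j+1$. Write elements of $F_q$ as rows. For $q\le j$ the boundary map $F_{q+1}\to F_q$ is right multiplication by an $n_{q+1}\times n_q$ matrix $d_q$ over $\Z G$. Cochains are then columns, and the coboundary is left multiplication by $d_q$. We put $d_{-1}=0$.

\begin{corollaryA}
Suppose that $G$ has an admissible family of infinite amenable subgroups. For each $q\le j$ and each $\varepsilon>0$ there are matrices $a,b,y,t$ over $R$ such that
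\begin{equation}\label{eq:identity}
1=d_{q-1}a+bd_q+yt\qquad\text{and}\qquad c(y)<\varepsilon.
\end{equation}
The matrix $z=d_qy$ satisfies
\begin{equation}\label{eq:z}
(1-d_qb)d_q=zt\qquad\text{and}\qquad c(z)\le\max\{1,\|d_q\|^2\}\,\varepsilon.
\end{equation}
\end{corollaryA}
\begin{proof}
Let $V$ be the quotient of the module of rows $R^{n_q}$ by the submodule generated by the rows of $d_q$. The rows of the identity matrix form a column of $n_q$ elements of $V$, and this column is a $q$-cocycle. By Theorem A, its image under the diagonal map $V\to\widehat V$ is a coboundary. So there are matrices $a_i$ over $R$ such that each row of $1-d_{q-1}a_i$, regarded as an element $v_i$ of $V$, has $|v_i|\to0$.

Take $a=a_i$ for a large $i$. The $k$th row of $1-d_{q-1}a$ is then equal in $V$ to $y_kt_k$, where $y_k$ is a row over $R$, $t_k$ is a matrix over $R$, and $\sum_kc(y_k)<\varepsilon$. Put $y=\bigoplus y_k$ and stack the $t_k$ to form $t$. Then $c(y)<\varepsilon$, and the rows of $1-d_{q-1}a-yt$ are zero in $V$. This matrix therefore has the form $bd_q$, which proves \eqref{eq:identity}. To obtain \eqref{eq:z}, multiply on the left by $d_q$ and use Lemma \ref{lem:weight}(1).
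\end{proof}

\begin{remark}
We have no bounds for $a$, $b$ or $t$. The estimates which follow use only the fact that their entries lie in $R$.
\end{remark}

\section{Positivity of determinants}

Let $\LL$ be the set of closed densely defined operators $x$ affiliated with $\N$ for which $\tr\log(1+|x|)<\infty$. For a square matrix $x$ over $\LL$ put $\det x=\exp\tr\log|x|\in[0,\infty)$. We use the following facts, due to Haagerup and Schultz \cite[\S2]{hs}. They hold equally in a corner of a matrix algebra.
\begin{itemize}
\item $\LL$ is a $*$-algebra and $\det$ is multiplicative.
\item A matrix over $\LL$ has determinant $1$ if it is \emph{unipotent}, that is, block triangular with identity diagonal blocks with respect to a finite chain of projections.
\end{itemize}

For a rectangular matrix $x$ over $\N$, let $\nu$ be the spectral measure of $x^*x$ with respect to $\tr$, and put
$$\rk x=\nu\bigl((0,\infty)\bigr),\qquad \log\detp x=\tfrac12\int_{(0,\infty)}\log t\,d\nu(t).$$
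The Moore--Penrose inverse of $x$ is denoted by $x^+$. Thus $xx^+$ is the projection onto the closure of the range of $x$, and $x^+x$ is the projection onto $(\ker x)^\perp$. If $\detp x>0$ then $x^+$ has entries in $\LL$. Since $\log(1+t)$ is at least $\log t$ and at least $\log2+\frac12\log t$, we have
\begin{equation}\label{eq:cdet}
2\log\detp x\le c(x),\qquad (\log2)\rk x+\log\detp x\le c(x).
\end{equation}

\begin{definition}
We say that $G$ satisfies (D) if $\detp x\ge1$ for every matrix $x$ over $R$.
\end{definition}

This is an instance of the measure-theoretic determinant conjecture of \cite{lsw}. Elek and Lippner \cite{el} proved it for sofic groups, by the approximation method of L\"uck \cite{luck94}. We include the argument because its finite models are needed again in \S5.

Recall that a \emph{sofic approximation} to $G$ is a sequence of maps $\sigma_i:G\to\operatorname{Sym}(X_i)$, with $X_i$ finite, such that each of the conditions
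$$\sigma_i(gg')x=\sigma_i(g)\sigma_i(g')x,\qquad \sigma_i(g)x\ne x\quad(g\ne1)$$
holds for a proportion of the points $x\in X_i$ which tends to $1$. The group is \emph{sofic} if it has such an approximation.

Put $Y_i=X_i\times\{0,1\}^{X_i}$. For $(x,\lambda)\in Y_i$ define $\omega_{x,\lambda}\in\Omega$ by $\omega_{x,\lambda}(h)=\lambda(\sigma_i(h^{-1})x)$. Let $fg\in R$ act on the free abelian group $\Z Y_i$ by
$$(x,\lambda)\longmapsto f(\omega_{x',\lambda})\,(x',\lambda),\qquad x'=\sigma_i(g)x.$$
Extending additively, we associate an integer matrix $y^{(i)}$ to every matrix $y$ over $R$. If $\sigma_i$ is a homomorphism then $\omega_{\sigma_i(g)x,\lambda}=g\omega_{x,\lambda}$, and so $y\mapsto y^{(i)}$ respects products.

\begin{lemma}\label{lem:models}
Let $y$ be a matrix over $R$, and let $\nu_i$ be $|Y_i|^{-1}$ times the counting measure on the eigenvalues of $y^{(i)*}y^{(i)}$, taken with multiplicity. The $\nu_i$ have uniformly bounded support and converge weakly to the spectral measure $\nu$ of $y^*y$. Consequently, sofic groups satisfy {\rm(D)}.
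\end{lemma}
\begin{proof}
The norm of $(\sum f_gg)^{(i)}$ is at most $\sum\|f_g\|_\infty$, so all the measures are supported in some $[0,K]$ with $K\ge1$. It is enough to compare moments. The calculation of $\tr(y^*y)^k$ involves finitely many elements of $G$ and finitely many coordinates of $\Omega$. For a proportion of points $x$ tending to $1$, the map $\sigma_i$ behaves at $x$ like a free action on all the elements involved. For such an $x$, the relevant coordinates of $\omega_{x,\lambda}$ are independent and uniformly distributed as $\lambda$ varies. The sum of the diagonal entries of $(y^{(i)*}y^{(i)})^k$ at $(x,\lambda)$ therefore has average $\tr(y^*y)^k$ over $\lambda$. The remaining points make a contribution which tends to zero.

The product of the non-zero eigenvalues of $y^{(i)*}y^{(i)}$ is a positive integer, so $\int_{(0,K]}\log t\,d\nu_i\ge0$. If $y$ has $l$ columns, this gives
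$$\nu_i\bigl((0,\eta)\bigr)\le l\log K/\log(1/\eta)\qquad(0<\eta<1).$$
It follows that $\nu_i(\{0\})\to\nu(\{0\})$, so weak convergence persists when the atoms at $0$ are removed. Since $\log$ is upper semicontinuous on $[0,K]$, we conclude that $\int_{(0,K]}\log t\,d\nu\ge0$.
\end{proof}

The next lemma extends (D) to certain matrices with denominators. The lower bound depends on the denominator alone.

\begin{lemma}\label{lem:schur}
Assume {\rm(D)}. Let $\alpha,y,z,w$ be matrices over $R$ such that $x=\alpha+yz^+w$ is defined and square. If $\det x>0$ then
$$\det x\ge(\detp z)^{-3}.$$
\end{lemma}
\begin{proof}
Put $s=z^*zz^*$, $\beta=yz^*$ and $\gamma=z^*w$. These are matrices over $R$. The polar decomposition of $z$ shows that $\detp s=(\detp z)^3$, that $z^+=z^*s^+z^*$, and that $z^*s^+s=z^*=ss^+z^*$. Hence
$$x=\alpha+\beta s^+\gamma,\qquad\beta s^+s=\beta,\qquad ss^+\gamma=\gamma.$$
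By (D), $s^+$ has entries in $\LL$. We have a factorization
$$W:=\begin{pmatrix}\alpha&-\beta\\ \gamma&s\end{pmatrix}
=\begin{pmatrix}1&-\beta s^+\\0&1\end{pmatrix}
\begin{pmatrix}x&0\\0&s\end{pmatrix}
\begin{pmatrix}1&0\\ s^+\gamma&1\end{pmatrix}.$$
Let $s=v|s|$ be the polar decomposition, and put $e=v^*v=s^+s$ and $J=1\oplus v$. Then $JJ^*W=W$, so $|J^*W|=|W|$. Moreover
$$J^*W=\begin{pmatrix}1&-\beta s^+v\\0&e\end{pmatrix}
\begin{pmatrix}x&0\\0&|s|\end{pmatrix}
\begin{pmatrix}1&0\\ s^+\gamma&e\end{pmatrix}.$$
All three factors lie in the corner defined by the projection $1\oplus e$, and the outer two are unipotent there. The determinant of $J^*W$ in this corner is thus $\det x\cdot\detp s$. As it is positive, $J^*W$ has no kernel in the corner, and therefore
$$\detp W=\det x\cdot(\detp z)^3.$$
But $W$ is a matrix over $R$, so $\detp W\ge1$.
\end{proof}

Finally we need a variant of the familiar formula for torsion in terms of a chain contraction. Consider a finite cochain complex of matrices $d_q$ over $\N$, so that $d_{q}d_{q-1}=0$. It is \emph{$L^2$-acyclic} if $\ker d_q$ is the closure of the range of $d_{q-1}$ for all $q$. Write $D$ for the square matrix, of degree $+1$, assembled from the $d_q$. For an operator which reverses the parity of degrees, the subscripts $\ev$ and $\odd$ denote its restrictions to the even and odd degrees.

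\begin{lemma}\label{lem:torsion}
Suppose that the complex is $L^2$-acyclic and that $\detp d_q>0$ for all $q$. Put $\rho=\sum(-1)^q\log\detp d_q$. Let $h$ be a matrix over $\LL$, of degree $-1$, such that $DhD=D$. Then
$$\log\det(D+h)_{\ev}=\rho,\qquad\log\det(D+h)_{\odd}=-\rho.$$
\end{lemma}
\begin{proof}
By acyclicity the even and odd ranks are equal, so these matrices are square. Put $k=D^+$ and $P=Dk$. Then $DP=0$, and acyclicity gives $kD=1-P$. We have $D^*k=0$, so
$$(D+k)^*(D+k)=D^*D+k^*k,$$
and the two summands are supported on $1-P$ and $P$ respectively. Reading off the determinants degree by degree proves the lemma when $h=k$.

In general $(1-P)hD=kDhD=1-P$, and hence
$$(D+h)(D+k)=P+hD+hk=1+PhD(1-P)+hk.$$
The middle term on the right preserves degrees, and the last lowers them by $2$. So the right hand side is unipotent with respect to the filtration by degree, refined by $P$. Its even and odd parts both have determinant $1$, and the general case follows from the case $h=k$.
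\end{proof}

\section{A vanishing theorem for $L^2$-torsion}

Let $X$ be a finite connected CW-complex with fundamental group $G$, and let $d_q$ be the matrix over $\Z G$ of the cellular boundary map $C_{q+1}(\widetilde X)\to C_q(\widetilde X)$. Following \cite[Chapter 3]{luck}, one calls $\widetilde X$ \emph{$\det$-$L^2$-acyclic} if its $L^2$-Betti numbers vanish and each $\detp d_q$ is positive. In that case
$$\rho^{(2)}(\widetilde X)=\sum_q(-1)^q\log\detp d_q.$$
The group von Neumann algebra embeds in $\N$ with the same trace, so all these quantities may be computed in $\N$.

\begin{theoremB}
Let $X$ be a finite aspherical CW-complex whose fundamental group $G$ has the following properties:
\begin{itemize}
\item[$(\alpha)$] $G$ is sofic, or more generally satisfies {\rm(D)};
\item[$(\beta)$] $G$ has an infinite amenable normal subgroup, or more generally an admissible family of infinite amenable subgroups.
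\end{itemize}
Then $\widetilde X$ is $\det$-$L^2$-acyclic and $\rho^{(2)}(\widetilde X)=0$.
\end{theoremB}

\begin{proof}
By Lemma \ref{lem:models} we may assume (D), which gives $\detp d_q\ge1$ for all $q$. Let $n=\dim X$ and let $\kappa\ge1$ be an upper bound for the numbers $\|d_q\|^2$. Fix $\varepsilon>0$. The cellular chain complex of $\widetilde X$ is a finite free resolution of $\Z$, so Corollary A applies in each degree $q\le n$. Denote the matrices it provides by $a_q,b_q,y_q,t_q$ and $z_q=d_qy_q$.

\medskip\noindent{\bf Claim 1.} The complex is $L^2$-acyclic.

\smallskip
Let $\Pi$ be the projection onto $\ker d_q\cap\ker d_{q-1}^*$. Its trace is the $q$th $L^2$-Betti number. Multiplying \eqref{eq:identity} on both sides by $\Pi$ gives $\Pi=\Pi y_qt_q\Pi$. By \eqref{eq:cdet} and (D),
$$\tr\Pi\le\rk y_q\le\varepsilon/\log2.$$
Since $\Pi$ does not depend on $\varepsilon$, it is zero.

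\medskip\noindent{\bf Claim 2.} The matrices $h_q=b_q+y_qz_q^+(1-d_qb_q)$ have entries in $\LL$ and satisfy $d_qh_qd_q=d_q$.

\smallskip
The first assertion holds because $\detp z_q\ge1$. For the second, \eqref{eq:z} gives
$$d_qh_qd_q=d_qb_qd_q+z_qz_q^+z_qt_q=d_qb_qd_q+z_qt_q=d_q.$$

\medskip
Assemble the $h_q$ into a matrix $h$ of degree $-1$, so that $DhD=D$. Write $\rho=\rho^{(2)}(\widetilde X)$. By Lemma \ref{lem:torsion}, the matrices $(D+h)_{\ev}$ and $(D+h)_{\odd}$ have determinants $e^{\rho}$ and $e^{-\rho}$. Each has the form $\alpha+yz^+w$, where $\alpha,y,z,w$ are matrices over $R$ and $z$ is the block sum of the $z_q$ with $q$ of one parity. Lemma \ref{lem:schur} therefore bounds both $\rho$ and $-\rho$ from below. Using \eqref{eq:cdet} and \eqref{eq:z}, we obtain
$$|\rho|\le3\sum_{q=0}^n\log\detp z_q\le\frac32\sum_{q=0}^nc(z_q)\le\frac32(n+1)\kappa\varepsilon.$$
Neither $n$ nor $\kappa$ depends on $\varepsilon$, so $\rho=0$.
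\end{proof}

A closed manifold has the homotopy type of a finite complex, and Theorem B applies to every such complex. Thus L\"uck's conjecture holds for all closed aspherical manifolds with sofic fundamental group.

The proof makes no use of the structure of the amenable subgroups. They need not be finitely generated, their group rings need not satisfy an Ore condition, and nothing is required of a quotient group. Amenable groups are sofic, so the vanishing theorem of Li and Thom for finite classifying spaces is the case $\mathcal S=\{G\}$.

\section{An application to torsion in homology}

A sequence $(G_i)$ of subgroups of finite index in $G$ is a \emph{Farber sequence} if, for each $g\ne1$, the proportion of points of $G/G_i$ fixed by $g$ tends to $0$. A descending chain of normal subgroups of finite index with trivial intersection is an example.

\begin{theoremC}
Let $G$ be a group of type $\mathrm{FP}_{j+1}$ which has an admissible family of infinite amenable subgroups. For every Farber sequence $(G_i)$,
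$$\lim_{i\to\infty}\frac{\log|\tors H_j(G_i,\Z)|}{[G:G_i]}=0.$$
\end{theoremC}
\begin{proof}
Choose a free resolution $F_*$ which has finite rank in degrees at most $j+1$, and write $d=d_j$. The actions on $X_i=G/G_i$ form a sofic approximation by homomorphisms, so the maps $y\mapsto y^{(i)}$ of \S3 respect products.

The matrix $d^{(i)}$ is the direct sum of $2^{|X_i|}$ copies of the transpose of the boundary matrix $\Z\otimes_{\Z G_i}F_{j+1}\to\Z\otimes_{\Z G_i}F_j$. The cokernel of this boundary matrix has the same torsion subgroup as $H_j(G_i,\Z)$, and transposition does not change the order of the torsion in a cokernel. Hence
$$\frac{\log|\tors H_j(G_i,\Z)|}{[G:G_i]}=\frac{\log|\tors\coker d^{(i)}|}{|Y_i|}.$$

Fix $\varepsilon>0$ and take $b,y,t$ and $z=dy$ from Corollary A in degree $j$. The image of $z^{(i)}$ lies in that of $d^{(i)}$, so there is a natural map
$$\tors\coker z^{(i)}\longrightarrow\tors\coker d^{(i)}.$$
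This map is onto. Indeed, a class on the right is represented by an integer vector $x=d^{(i)}\xi$ with $\xi$ rational. The integer vector $(1-d^{(i)}b^{(i)})x$ represents the same class. By \eqref{eq:z} it equals $z^{(i)}t^{(i)}\xi$, and so it also represents a torsion class in $\coker z^{(i)}$.

The order of $\tors\coker z^{(i)}$ is the greatest common divisor of the non-zero minors of $z^{(i)}$ of largest size. By the Cauchy--Binet formula this is at most the product of the non-zero singular values, which in turn is at most $\det(1+z^{(i)*}z^{(i)})^{1/2}$. Lemma \ref{lem:models} now gives
$$\limsup_{i\to\infty}\frac{\log|\tors\coker d^{(i)}|}{|Y_i|}\le\tfrac12c(z)\le\tfrac12\max\{1,\|d\|^2\}\,\varepsilon,$$
and $\varepsilon$ was arbitrary.
\end{proof}

L\"uck \cite{luck13} obtained this conclusion for closed aspherical manifolds whose fundamental group has a non-trivial elementary amenable normal subgroup. Kar, Kropholler and Nikolov \cite{kkn} obtained it for amenable groups, and the methods of \cite{abfg,llmsu1,llmsu2} give many further cases. It is conjectured in \cite{luck13} that the alternating sum of these limits computes the $L^2$-torsion of a closed aspherical manifold. That conjecture is not needed here, because Theorems B and C evaluate its two sides separately. Together they confirm it for manifolds whose fundamental group is residually finite and satisfies $(\beta)$.

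\section{Graphs of groups, and the role of soficity}

The family $\mathcal S$ enters Corollary A, and hence Theorems B and C, only through the vanishing of $H^*(G,\widehat V)$. Any other way of propagating this vanishing from subgroups will serve. Here is one.

\begin{proposition}
Let $G$ be a countable group which is the fundamental group of a graph of groups. Suppose that every vertex group and every edge group has an admissible family of infinite amenable subgroups. Then Theorems B and C hold for $G$ without the assumption that $G$ itself has such a family.
\end{proposition}
\begin{proof}
By Theorem A, the vertex and edge groups have no cohomology with coefficients in $\widehat V$. The Mayer--Vietoris sequence of the graph of groups shows that $H^*(G,\widehat V)=0$.
\end{proof}

In particular this covers graphs of infinite amenable groups. For the growth of torsion it may be compared with \cite{llmsu1}, where the edge groups are taken to be elementary amenable.

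We do not know whether $(\alpha)$ can be dropped from Theorem B. Wegner assumes only that $\detp x\ge1$ for matrices over $\Z G$, which is formally weaker than (D); we need the larger ring $R$ to hold the towers of Lemma \ref{lem:tower}. Some arithmetic information of this kind is built into the conclusion. Given an invertible matrix $x$ over $\Z G$, one can attach cells to $X$ to obtain a homotopy equivalence with Whitehead torsion $[x]$, and this changes $\rho^{(2)}$ by $\pm\log\det x$; see \cite[Chapter 3]{luck}. So if the conclusion of Theorem B holds for all finite classifying spaces of $G$, then every such $x$ has determinant $1$. That statement is itself the case of the determinant conjecture which concerns invertible matrices.

\end{document}
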